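\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{Mtheorem*}{Main Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Compact families of Jacobians with $g-1$ moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

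\section*{Summary}

Let $M_g^{\ct}$ be the moduli space of complex curves of compact type of genus $g\geq 2$, and let $T_g$ be its image in the moduli space $A_g$ of principally polarized abelian varieties. We construct compact subvarieties of $M_g^{\ct}$ of dimension $g-1$ whose general member is a smooth curve. There is one through every hyperelliptic curve of compact type. The simplest is the closure of the family $y^2=f(z)$, where $f$ has degree $2g+1$ and $f'$ is a square.

This raises the lower bound for the largest dimension of a compact subvariety of $T_g$ from $\lfloor 2g/3\rfloor$ to $g-1$. Together with upper bounds of Grushevsky, Mondello, Salvati Manni and Tsimerman, it determines that dimension for all $g\leq 15$. In every genus it determines the maximum among Hodge generic subvarieties, and also the maximum within the hyperelliptic locus. The answer is $g-1$ each time.

The subvarieties are defined on the moduli space of stable marked curves of genus $0$. We fix the residues of a logarithmic differential and require all of its zeros to have even order.

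\setcounter{section}{-1}
\section{Introduction}

Let $g\geq 2$. The Jacobian of a stable curve of genus $g$ is an abelian variety exactly when the dual graph of the curve is a tree, and such a curve is said to be of \emph{compact type}. The image $T_g\subset A_g$ of $M_g^{\ct}$ is the closure of the locus of Jacobians of smooth curves. We study how many moduli a compact family of Jacobians can have over $\BC$. Define
\begin{align*}
\tau(g)&:=\max\{\dim Z\mid Z\subset T_g\text{ a compact subvariety}\},\\
\sigma(g)&:=\max\{\dim Z\mid Z\subset M_g^{\ct}\text{ a compact subvariety meeting }M_g\}.
\end{align*}
Subvarieties are irreducible, so the Torelli theorem gives $\sigma(g)\leq\tau(g)$.

\subsection{Compact subvarieties of moduli spaces}

Diaz \cite{Diaz} showed that a compact subvariety of $M_g^{\ct}$ has dimension at most $2g-3$. In characteristic $p$ the locus of curves of $p$-rank $0$ is complete of exactly this dimension (Faber--van der Geer \cite{FvdG}), and for odd $p$ its hyperelliptic part has dimension $g-1$ (Glass--Pries \cite{GP}). The situation over $\BC$ is different. Keel and Sadun \cite{KS} improved the upper bound to $2g-4$ for $g\geq 3$. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} then determined the largest dimension of a compact subvariety of $A_g$. For Jacobians they obtained
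\begin{equation}\label{known}
\tau(g)\geq\lfloor 2g/3\rfloor\quad\text{for all }g,\qquad\qquad \tau(g)\leq g-1\quad\text{for }g\leq 15.
\end{equation}
These bounds differ as soon as $g\geq 4$.

The lower bound in (\ref{known}) comes from products of families of genus at most $3$, so for $g\geq 4$ it says nothing about $\sigma(g)$. The constructions known to us whose general member is smooth give much less. Hyperplane sections in the Satake compactification give surfaces. Kodaira's method of iterated branched covers gives dimension about $\log_2 g$, even inside $M_g$ (see Zaal \cite{Zaal}). For a prime $N$, the curves $y^N=f(z)$ with $\deg f=N$ degenerate only to curves of compact type, and they have $N-3\approx\sqrt{2g}$ moduli.

\subsection{Polynomials whose derivative is a square}

We begin with an example that contains the idea. A hyperelliptic curve $y^2=f(z)$ leaves $M_g^{\ct}$ when its branch points form a cluster of even size. When $k$ roots of $f$ come together, exactly $k-1$ roots of $f'$ come together with them. If every root of $f'$ has even multiplicity, then $k$ must therefore be odd. For $\deg f=2g+1$, asking $f'$ to be a square imposes only $g$ conditions on the $2g-1$ moduli of the curve. This suggests the following statement.

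\begin{proposition*}[see Proposition \ref{explicit}]
Let $h$ run over the monic polynomials of degree $g$ and let $c$ run over $\BC$. The closure in $M_g^{\ct}$ of the set of smooth curves of genus $g$ of the form
$$y^2=c+(2g+1)\int_0^z h(u)^2\,du$$
is compact of dimension $g-1$.
\end{proposition*}

Polynomials and rational functions with this kind of ramification are classical in the realization of alternating groups as Galois groups; see Mestre \cite{Mestre}. We have not seen them used to produce compact families.

\subsection{Differentials with prescribed residues}

The roots of $f'$ are the zeros of the differential $df/f$, whose residues at the roots of $f$ all equal $1$. To make the example move, we allow any residues $a=(a_1,\ldots,a_n)$ at the $n=2g+2$ branch points, provided that their sum is zero and no proper nonempty partial sum is zero. We call such an $a$ \emph{non-resonant}. The configurations for which the resulting differential has only zeros of even order form a union of fibers of the isoresidual maps of Gendron and Tahar \cite{GT}, from whom we take the notion of resonance.

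\subsection{Main theorem and plan of the proof}

Let $H_g\subset M_g$ be the hyperelliptic locus and let $H_g^{\ct}$ be its closure in $M_g^{\ct}$.

\begin{Mtheorem*}[see Theorem \ref{main}]
Every point of $H_g^{\ct}$ lies on a compact subvariety of $H_g^{\ct}$ of dimension $g-1$ whose general member is smooth. The image of this subvariety in $A_g$ also has dimension $g-1$.
\end{Mtheorem*}

The proof takes place on $\Mbar_{0,n}$ and has three steps.

\subsubsection*{Step 1: Passage to genus $0$}
The preimage of $H_g^{\ct}$ in $\Mbar_{0,n}$ is the open set $U$ of curves all of whose components have an even number of special points. A compact subvariety of $U$ has dimension at most $g-1$, and it meets $M_{0,n}$ if equality holds.

\subsubsection*{Step 2: The closed sets $W_a$}
For non-resonant $a$, the differential with residues $a$ has a pole at every node of every stable curve. Its zeros therefore stay away from the nodes. We deduce that the set $W_a\subset\Mbar_{0,n}$ where all zeros have even order is closed and is locally defined by $g$ equations. Counting the zeros on each component shows that $W_a\subset U$.

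\subsubsection*{Step 3: Choice of the residues}
On a given curve in $U$, we find an irreducible set of differentials with zeros of even order that spans the space of all logarithmic differentials. One of its members must be non-resonant, so the $W_a$ cover $U$.

\subsection{Maximal dimensions}

Call a subvariety of $A_g$ \emph{Hodge generic} if one of its points has Mumford--Tate group $\mathrm{GSp}_{2g}$. Combining the Main Theorem with the known upper bounds gives the following.

\begin{corollary*}[see Corollary \ref{maxdim}]
Let $g\geq 2$.
\begin{enumerate}[label=(\alph*)]
\item If $g\leq 15$ or $g=17$, then $\sigma(g)=\tau(g)=g-1$.
\item The largest dimension of a compact Hodge generic subvariety of $T_g$ is $g-1$.
\item The largest dimension of a compact subvariety of $H_g^{\ct}$ is $g-1$.
\item If $g\geq 3$, then $g-1\leq\sigma(g)\leq\tau(g)\leq 2g-4$.
\end{enumerate}
\end{corollary*}

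In particular $\sigma(g)$ grows linearly. Steps 1 and 2 apply to cyclic covers of any degree $r$, and we carry them out in that generality. The case $r=3$ shows that linear growth also occurs outside the hyperelliptic locus (Proposition \ref{trigonal}).

\subsection{Outlook}

For $g=16$ and $g\geq 18$, the space $A_g$ contains compact Shimura varieties of dimension greater than $g-1$. We prove no new upper bound for $T_g$, so in these genera we determine $\sigma(g)$ and $\tau(g)$ only within a factor of $2$. Our families all contain singular curves and all lie in proper closed subsets of $M_g^{\ct}$. They do not improve the bounds for compact subvarieties of $M_g$, or for compact subvarieties through a general point of $M_g^{\ct}$.

\section*{Outline}

\noindent\textbf{Section 1.} We define the open set $U\subset\Mbar_{0,n}$, bound the dimension of its compact subvarieties, and relate it to curves of compact type.

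\medskip
\noindent\textbf{Section 2.} We describe the poles and zeros of a differential with non-resonant residues.

\medskip
\noindent\textbf{Section 3.} We construct the compact sets $W_a$ and compute their dimension.

\medskip
\noindent\textbf{Section 4.} We show that for $r=2$ these sets cover $U$.

\medskip
\noindent\textbf{Section 5.} We prove the Main Theorem and its consequences.

\section*{Notation and conventions}

All varieties are over $\BC$, and all moduli spaces are coarse. A subvariety is closed and irreducible. In Sections 1 to 3 we fix integers $r\geq 2$ and $m\geq 1$ and set
$$n:=rm+2.$$
The hyperelliptic case is $r=2$ and $m=g$. We write
\begin{center}
\begin{tabular}{ll}
$[n]$ & for the set $\{1,\ldots,n\}$,\\
$V$ & for the space of all $a\in\BC^n$ with $a_1+\cdots+a_n=0$,\\
$a_I$ & for the sum $\sum_{i\in I}a_i$, where $a\in V$ and $I\subset[n]$,\\
$J$ & for the Torelli morphism $M_g^{\ct}\to A_g$.
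\end{tabular}
\end{center}
The morphism $J$ is proper, and it is injective on $M_g$.

\section{Marked trees and their cyclic covers}

\subsection{Nodes and strata}

By Knudsen \cite{Knudsen}, stable curves $(C,x_1,\ldots,x_n)$ of genus $0$ have a fine moduli space $\Mbar_{0,n}$, which is smooth and projective of dimension $n-3$. We denote the universal curve by $\pi\colon\CC\to\Mbar_{0,n}$.

A point of $C$ is \emph{special} if it is a node or a marked point. For an irreducible component $E$, let $s_E\geq 3$ be the number of special points on $E$. A node divides $C$ into two connected subcurves, which we call its \emph{sides}. For a special point $p\in E$, define $I_{E,p}\subset[n]$ as follows. If $p=x_i$, then $I_{E,p}:=\{i\}$. If $p$ is a node, then $I_{E,p}$ is the set of marks on the side of $p$ that does not contain $E$. For fixed $E$, these sets are nonempty and partition $[n]$.

The curves with a given marked dual tree form a locally closed \emph{stratum} $S\cong\prod_E M_{0,s_E}$. It is affine, and the curves in $\overline S\setminus S$ have more nodes than those in $S$.

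\begin{lemma}\label{count}
We have $\sum_{E\subset C}(s_E-2)=n-2$. If $C'$ is a side of a node and carries $k$ marks, then $\sum_{E\subset C'}(s_E-2)=k-1$.
\end{lemma}

\begin{proof}
If $C$ has $v$ components, then it has $v-1$ nodes, so $\sum_{E\subset C} s_E=n+2(v-1)$. If $C'$ has $v'$ components, then in the same way $\sum_{E\subset C'} s_E=k+1+2(v'-1)$.
\end{proof}

\subsection{The open set $U$}

\begin{lemma}\label{equiv}
For $C\in\Mbar_{0,n}$ the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item The number of marks on each side of each node is $\equiv 1\pmod r$.
\item We have $s_E\equiv 2\pmod r$ for each component $E$.
\end{enumerate}
If they hold, then $C$ has at most $m-1$ nodes.
\end{lemma}

\begin{proof}
Under (a) we have $n=\sum_p|I_{E,p}|\equiv s_E\pmod r$, which gives (b). The converse follows from the second formula of Lemma \ref{count}. Under (b) each $s_E-2$ is a positive multiple of $r$. These numbers add up to $rm$, so $C$ has at most $m$ components.
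\end{proof}

\begin{definition}
We call $C$ \emph{$r$-divisible} if it satisfies the conditions of Lemma \ref{equiv}. The set of $r$-divisible curves is denoted by $U\subset\Mbar_{0,n}$.
\end{definition}

By condition (a), the set $U$ is the complement of a union of boundary divisors. It is thus open, and it contains $M_{0,n}$.

\begin{proposition}\label{upper}
Let $Z\subset U$ be a compact subvariety whose general member has $\nu$ nodes. Then $\dim Z\leq m-1-\nu$. In particular $\dim Z\leq m-1$, and equality implies that $Z$ meets $M_{0,n}$.
\end{proposition}

\begin{proof}
We use induction on $\dim Z$. If $Z$ is a point, the claim is the last assertion of Lemma \ref{equiv}.

Suppose that $\dim Z>0$, and let $S$ be the stratum containing the general point of $Z$. Then $Z\subset\overline S$. The set $Z\cap S$ is dense and open in $Z$, and it is affine because it is closed in $S$. A compact variety of positive dimension is not affine, so $Z\setminus S$ is nonempty. The complement of a dense affine open subset of a variety has pure codimension one. Any component $Z'$ of $Z\setminus S$ therefore has dimension $\dim Z-1$, and its members have at least $\nu+1$ nodes. By induction $\dim Z-1\leq m-2-\nu$.
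\end{proof}

\subsection{Cyclic covers}\label{covers}

A point of $M_{0,n}$ determines a $\BZ/r\BZ$-cover of $\BP^1$ with monodromy $1$ at $x_1,\ldots,x_{n-1}$ and monodromy $-1$ at $x_n$. In a coordinate with $x_n=\infty$, this is the smooth projective model of
\begin{equation}\label{cyclic}
y^r=\prod_{i<n}(z-x_i).
\end{equation}
Its genus is $g=r(r-1)m/2$. In this subsection we assume that $g\geq 2$.

We use the following standard consequence of the theory of admissible covers (\cite{HM}, \cite{ACV}; see also \cite{Fed}). The above construction extends to a morphism
$$\eta\colon\Mbar_{0,n}\longrightarrow\Mbar_g.$$
The curve $\eta(C)$ is the stable model of a connected nodal curve $\tilde C$ with an action of $\BZ/r\BZ$ and quotient $C$. The nodes of $\tilde C$ are the points lying over the nodes of $C$. Over each component $E$, the cover is unramified outside the special points. Its monodromy at a special point $p$ is the sum of the monodromies of the marks in $I_{E,p}$.

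\begin{proposition}\label{eta}
\hfill
\begin{enumerate}[label=(\alph*)]
\item The restriction $\eta\colon M_{0,n}\to M_g$ has finite fibers.
\item We have $\eta(U)\subset M_g^{\ct}$.
\item If $r=2$, then $\eta^{-1}(M_g^{\ct})=U$ and $\eta(U)=H_g^{\ct}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A smooth curve of genus at least $2$ has only finitely many actions of $\BZ/r\BZ$. Each of them determines the quotient and the unordered set of branch points. This proves (a).

Passing to the stable model preserves the first Betti number of the dual graph. So $\eta(C)$ is of compact type if and only if the dual graph of $\tilde C$ is a tree.

Let $C\in U$. The monodromy at a node is, up to sign, the number of marks on the side not containing $x_n$. It therefore equals $\pm1$, and the cover is totally ramified at every special point. Hence exactly one component of $\tilde C$ lies over each component of $C$, and exactly one node lies over each node. The two dual graphs agree, which proves (b).

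Let $r=2$ and $C\notin U$. Then some node has an even number of marks on each side, so it has two preimages in $\tilde C$. The preimage of each side is connected, since that side is connected and contains a branch point. Thus the dual graph of $\tilde C$ contains a cycle. This gives the first equality in (c). The second follows because the image of $\eta$ is the closure of $H_g$ in $\Mbar_g$.
\end{proof}

\begin{remark}
Part (c) is the usual description of the boundary of the hyperelliptic locus, as in Cornalba--Harris \cite{CH}.
\end{remark}

\section{Logarithmic differentials}

\subsection{Residues}

For $C\in\Mbar_{0,n}$, let
$$L(C):=H^0\bigl(C,\omega_C(x_1+\cdots+x_n)\bigr).$$
An element of $L(C)$ consists of a meromorphic differential on each component, regular outside the special points and with at most simple poles there, such that the two residues at each node add up to zero.

\begin{lemma}\label{residue}
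Taking residues at the marked points gives an isomorphism $L(C)\to V$. For each $a\in V$, there is a section $\omega_a$ of $\omega_\pi(\sum_i x_i)$ on $\CC$ whose restriction to every fiber has residues $a$.
\end{lemma}

\begin{proof}
Push forward the residue sequence
$$0\longrightarrow\omega_\pi\longrightarrow\omega_\pi\Bigl(\sum_i x_i\Bigr)\longrightarrow\bigoplus_i\CO_{x_i}\longrightarrow 0.$$
The fibers have genus $0$, so $\pi_*\omega_\pi=0$. Under the trace isomorphism $R^1\pi_*\omega_\pi\cong\CO$, the connecting map $\CO^n\to\CO$ is the sum. Hence $\pi_*\omega_\pi(\sum_i x_i)\cong V\otimes\CO$. The same computation on a single fiber gives the first statement.
\end{proof}

\subsection{The non-resonant case}

\begin{definition}
A vector $a\in V$ is \emph{non-resonant} if $a_I\neq 0$ for all $\varnothing\neq I\subsetneq[n]$.
\end{definition}

\begin{lemma}\label{zeros}
Let $a$ be non-resonant, and let $E$ be a component of a curve $C\in\Mbar_{0,n}$. Then $\omega_a|_E$ has a simple pole at every special point of $E$, and it has exactly $s_E-2$ zeros, counted with multiplicity.
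\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{res}
\Res_p(\omega_a|_E)=a_{I_{E,p}}
\end{equation}
for every special point $p\in E$. For a marked point this holds by definition. For a node $p$, let $C'$ be the side not containing $E$, and add up the residue theorem over the components of $C'$. The contributions of the nodes of $C'$ cancel. So the residue at $p$ on the branch in $C'$ is $-a_{I_{E,p}}$, and (\ref{res}) follows.

By non-resonance, all the residues (\ref{res}) are nonzero. A differential on $\BP^1$ with exactly $s_E$ poles, all simple, has $s_E-2$ zeros.
\end{proof}

Thus $\omega_a$, viewed as a section of the line bundle $\omega_\pi(\sum_i x_i)$, has finitely many zeros on each fiber, and none of them is a special point.

\section{The compact sets $W_a$}

Fix a non-resonant vector $a\in V$.

\begin{definition}
Let $W_a\subset\Mbar_{0,n}$ be the set of curves $C$ on which every zero of $\omega_a$ has order divisible by $r$.
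\end{definition}

\subsection{Local equations}

\begin{lemma}\label{powers}
In the affine space of monic polynomials of degree $re$, the $r$-th powers of monic polynomials form the common zero set of $(r-1)e$ regular functions.
\end{lemma}

\begin{proof}
Write $P=z^{re}+c_1z^{re-1}+\cdots+c_{re}$ and $h=z^e+u_1z^{e-1}+\cdots+u_e$. For $1\leq j\leq e$, the coefficient of $z^{re-j}$ in $h^r$ is $ru_j$ plus a polynomial in $u_1,\ldots,u_{j-1}$. So there is exactly one $h$ for which these coefficients equal $c_1,\ldots,c_e$, and it depends polynomially on $c_1,\ldots,c_e$. The polynomial $P$ is an $r$-th power if and only if its other $(r-1)e$ coefficients agree with those of $h^r$.
\end{proof}

\begin{lemma}[Key Lemma]\label{key}
The set $W_a$ is Zariski closed in $\Mbar_{0,n}$ and is contained in $U$. Each of its irreducible components has codimension at most $(r-1)m$.
\end{lemma}

\begin{proof}
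Let $C\in W_a$. By Lemma \ref{zeros}, the number $s_E-2$ is the sum of the orders of the zeros of $\omega_a$ on $E$. It is therefore divisible by $r$ for every $E$, and so $C\in U$.

For the other assertions we work in the analytic topology near an arbitrary point $C\in\Mbar_{0,n}$. Let $q_1,\ldots,q_\ell$ be the zeros of $\omega_a$ on $C$, with orders $\mu_1,\ldots,\mu_\ell$. By Lemmas \ref{count} and \ref{zeros} we have $\sum_j\mu_j=rm$, and no $q_j$ is special. In particular $\pi$ is smooth at each $q_j$.

Choose a neighborhood $B$ of $C$ and pairwise disjoint neighborhoods $N_j\cong B\times D_j$ of the $q_j$ in $\CC$, where $D_j$ is a disc and $\pi$ is the first projection. Trivialize $\omega_\pi(\sum_i x_i)$ on each $N_j$. By the Weierstrass preparation theorem, after shrinking the $D_j$ and $B$, the section $\omega_a$ is on $N_j$ the product of a unit and a polynomial $P_j(b,z)$. This polynomial is monic of degree $\mu_j$ in $z$, its coefficients are holomorphic in $b\in B$, and all of its roots lie in $D_j$. Since $\pi$ is proper, we can shrink $B$ further so that every zero of $\omega_a$ over $B$ lies in one of the $N_j$. Then
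$$W_a\cap B=\{b\in B\mid P_j(b,z)\text{ is an $r$-th power in $\BC[z]$ for every }j\}.$$
There are two cases.

\medskip
\noindent\emph{Case 1: Some $\mu_j$ is not divisible by $r$.} A polynomial of degree $\mu_j$ is then never an $r$-th power, so $W_a\cap B$ is empty.

\medskip
\noindent\emph{Case 2: Every $\mu_j$ is divisible by $r$.} By Lemma \ref{powers}, the set $W_a\cap B$ is defined by
$$\sum_j(r-1)\frac{\mu_j}{r}=(r-1)m$$
holomorphic equations.

\medskip
Thus $W_a$ is a closed analytic subset of $\Mbar_{0,n}$, of codimension at most $(r-1)m$ at each of its points. It is algebraic by Chow's theorem.
\end{proof}

\subsection{Dimension}

\begin{theorem}\label{Wa}
Every irreducible component of $W_a$ is a compact subvariety of $U$ of dimension $m-1$ that meets $M_{0,n}$.
\end{theorem}

\begin{proof}
By Lemma \ref{key}, such a component is closed in the projective variety $\Mbar_{0,n}$, lies in $U$, and has dimension at least
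$$(n-3)-(r-1)m=m-1.$$
The remaining assertions follow from Proposition \ref{upper}.
\end{proof}

\section{Choice of the residues}

In this section $r=2$, and $n=2m+2\geq 4$ is allowed to vary. We call an element of $L(C)$ \emph{even} if it has a pole at every special point and all of its zeros have even order.

\begin{lemma}\label{span}
Let $C\in\Mbar_{0,n}$ be $2$-divisible. There is a subset $R(C)\subset L(C)$, irreducible in the Zariski topology, which consists of even differentials and spans $L(C)$.
\end{lemma}

\begin{proof}
We use induction on the number of nodes.

\medskip
\noindent\emph{Case 1: The curve $C$ is smooth.} Choose a coordinate $z$ in which all marked points are finite, and let $F:=\prod_{i=1}^n(z-x_i)$. Then $L(C)$ consists of the differentials $P\,dz/F$ with $\deg P\leq 2m$. Define
$$R(C):=\Bigl\{\frac{h^2\,dz}{F}\Bigm|\deg h\leq m\text{ and }h(x_i)\neq 0\text{ for all }i\Bigr\}.$$
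These differentials are even; note that the order at $\infty$ is $2(m-\deg h)$. The set $R(C)$ is the image of a dense open subset of a vector space, so it is irreducible.

Suppose that a linear form on $L(C)$ vanishes on $R(C)$. By density it vanishes on $h^2\,dz/F$ for all $h$ of degree at most $m$. By polarization it vanishes on $z^iz^j\,dz/F$ for all $0\leq i,j\leq m$. Hence it is zero, and $R(C)$ spans $L(C)$.

\medskip
\noindent\emph{Case 2: The curve $C$ has a node $p$.} Let $C'$ and $C''$ be the sides of $p$, each with $p$ as an additional marked point. Both are stable and have an even number of marks. The numbers $s_E$ are unchanged, so both are $2$-divisible. Let $\rho'$ and $\rho''$ be the linear forms on $L(C')$ and $L(C'')$ given by the residue at $p$. They are nonzero by Lemma \ref{residue}, and
$$L(C)=\{(\omega',\omega'')\in L(C')\times L(C'')\mid\rho'(\omega')+\rho''(\omega'')=0\}.$$
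Consider the bilinear map
$$\beta\colon L(C')\times L(C'')\longrightarrow L(C),\qquad(\omega',\omega'')\mapsto\bigl(\rho''(\omega'')\,\omega',\,-\rho'(\omega')\,\omega''\bigr),$$
and put $R(C):=\beta\bigl(R(C')\times R(C'')\bigr)$. This set is irreducible. Its elements are even, because $\rho'$ and $\rho''$ do not vanish on even differentials.

By bilinearity and the induction hypothesis, the span of $R(C)$ contains the whole image of $\beta$. For $\omega=(\omega',\omega'')\in L(C)$ we have $\beta(\omega',\omega'')=\rho''(\omega'')\,\omega$. So the span contains every $\omega\in L(C)$ with nonzero residue at $p$. These form the complement of a hyperplane in $L(C)$, and hence the span is all of $L(C)$.
\end{proof}

\begin{proposition}\label{cover}
For $r=2$, the set $U$ is the union of the $W_a$ for all non-resonant $a\in V$.
\end{proposition}

\begin{proof}
Let $C\in U$, and identify $L(C)$ with $V$ by Lemma \ref{residue}. The vectors that fail to be non-resonant form a finite union of hyperplanes in $V$. If $R(C)$ lay in this union, then by irreducibility it would lie in one of the hyperplanes, contrary to Lemma \ref{span}. So $R(C)$ contains $\omega_a|_C$ for some non-resonant $a$, which means that $C\in W_a$. The opposite inclusion is part of Lemma \ref{key}.
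\end{proof}

\section{Compact families of Jacobians}

\subsection{Proof of the Main Theorem}

\begin{lemma}\label{image}
In the setting of Subsection \ref{covers}, let $a$ be non-resonant and let $W$ be an irreducible component of $W_a$. Then $\eta(W)$ is a compact subvariety of $M_g^{\ct}$ meeting $M_g$, and
$$\dim\eta(W)=\dim J(\eta(W))=m-1.$$
\end{lemma}

\begin{proof}
By Theorem \ref{Wa}, the variety $W$ is compact of dimension $m-1$, lies in $U$, and has $W\cap M_{0,n}$ as a dense open subset. By Proposition \ref{eta}(b), its image lies in $M_g^{\ct}$. By Proposition \ref{eta}(a) and the Torelli theorem, both $\eta$ and $J\circ\eta$ have finite fibers on $W\cap M_{0,n}$.
\end{proof}

\begin{theorem}[Main Theorem]\label{main}
Let $g\geq 2$ and $X\in H_g^{\ct}$. There is a compact subvariety $Z\subset H_g^{\ct}$ containing $X$ and meeting $H_g$ such that $\dim Z=\dim J(Z)=g-1$.
\end{theorem}

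\begin{proof}
Take $r=2$ and $m=g$. By Proposition \ref{eta}(c), we have $X=\eta(C)$ for some $C\in U$. By Proposition \ref{cover}, the point $C$ lies on an irreducible component $W$ of $W_a$ for some non-resonant $a$. Lemma \ref{image} shows that $Z:=\eta(W)$ has the required properties.
\end{proof}

\begin{remark}
A chain of $g$ elliptic curves glued at $2$-torsion points lies in $H_g^{\ct}$. So every product of $g$ elliptic curves belongs to a compact family with $g-1$ moduli whose general member is the Jacobian of a smooth curve.
\end{remark}

\subsection{Explicit families}

Let $r$ and $m$ be as in Subsection \ref{covers}, and consider
$$a:=(1,\ldots,1,1-n).$$
This vector is non-resonant, since $a_I=|I|$ if $n\notin I$, and $a_I=|I|-n$ if $n\in I$. On a smooth curve with $x_n=\infty$ we have $\omega_a=df/f$, where $f:=\prod_{i<n}(z-x_i)$. Such a curve lies in $W_a$ if and only if
\begin{equation}\label{derivative}
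f'=(n-1)\,h^r
\end{equation}
for a monic polynomial $h$ of degree $m$. The example $f=z^{n-1}-1$ shows that $W_a$ is nonempty.

\begin{proposition}\label{explicit}
Let $g\geq 2$. Let $Z_g$ be the closure in $M_g^{\ct}$ of the set of curves $y^2=f(z)$, where $f$ is squarefree and of the form
$$f(z)=c+(2g+1)\int_0^z h(u)^2\,du$$
with $c\in\BC$ and $h$ monic of degree $g$. Then $Z_g$ is a compact subvariety of dimension $g-1$. It is unirational and defined over $\BQ$.
\end{proposition}

\begin{proof}
Take $r=2$ and $m=g$. By (\ref{cyclic}) and (\ref{derivative}), the given set of curves is $\eta(W_a\cap M_{0,n})$. By Theorem \ref{Wa}, the set $W_a\cap M_{0,n}$ is dense in $W_a$. Hence $Z_g=\eta(W_a)$, which is compact of dimension $g-1$ by Lemma \ref{image}.

The pairs $(h,c)$ for which $f$ is squarefree form a nonempty open subset of an affine space. This open set dominates $Z_g$ by a morphism defined over $\BQ$. So $Z_g$ is irreducible, unirational and defined over $\BQ$.
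\end{proof}

\begin{remark}
The curve $Z_2$ is the closure of the pencil $y^2=3z^5-10z^3+15z+c$. For $c=\pm 8$ the polynomial has a triple root, and the stable limit is a union of two elliptic curves. For $c\to\infty$ the limit is the smooth curve $y^2=z^5+1$.
\end{remark}

\begin{proposition}\label{trigonal}
If $g\geq 6$ is divisible by $3$, then $M_g^{\ct}$ contains a compact subvariety of dimension $g/3-1$ whose general member is smooth and not hyperelliptic.
\end{proposition}

\begin{proof}
Apply Lemma \ref{image} with $r=3$, with $m=g/3$, and with $a$ as above. The general member has a map of degree $3$ to $\BP^1$. By the Castelnuovo--Severi inequality, a curve with maps of degrees $2$ and $3$ to $\BP^1$ has genus at most $2$.
\end{proof}

\subsection{Comparison with the upper bounds}

We use three results from the literature.

\begin{theorem}[\cite{GMST}, Theorems A and B]\label{gmst}
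Let $Z\subset A_g$ be a compact subvariety. If $Z$ is Hodge generic, or if $g\leq 15$, or if $g=17$, then $\dim Z\leq g-1$.
\end{theorem}

\begin{theorem}[\cite{KS}]\label{ks}
For $g\geq 3$, a compact subvariety of $M_g^{\ct}$ has dimension at most $2g-4$.
\end{theorem}

\begin{theorem}[\cite{ACampo}, \cite{Deligne}]\label{generic}
The Jacobian of a very general hyperelliptic curve of genus $g$ has Mumford--Tate group $\mathrm{GSp}_{2g}$.
\end{theorem}

The last statement combines two facts. By A'Campo, the monodromy group of the family of all hyperelliptic curves has finite index in $\mathrm{Sp}_{2g}(\BZ)$. By Deligne, the Mumford--Tate group of a very general fiber contains a subgroup of finite index of the monodromy group.

\begin{corollary}\label{maxdim}
Let $g\geq 2$.
\begin{enumerate}[label=(\alph*)]
\item If $g\leq 15$ or $g=17$, then $\sigma(g)=\tau(g)=g-1$.
\item The largest dimension of a compact Hodge generic subvariety of $T_g$ is $g-1$.
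\item The largest dimension of a compact subvariety of $H_g^{\ct}$ is $g-1$.
\item If $g\geq 3$, then $g-1\leq\sigma(g)\leq\tau(g)\leq 2g-4$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main} gives $g-1\leq\sigma(g)\leq\tau(g)$, so (a) follows from Theorem \ref{gmst}. Since $J$ is proper, every compact subvariety of $T_g$ is the image of a compact subvariety of $M_g^{\ct}$. So (d) follows from Theorem \ref{ks}.

For (b), use Theorem \ref{generic} to choose $X\in H_g$ whose Jacobian has Mumford--Tate group $\mathrm{GSp}_{2g}$. Let $Z$ be a subvariety through $X$ as in Theorem \ref{main}. Then $J(Z)$ is compact, Hodge generic and of dimension $g-1$. The upper bound is Theorem \ref{gmst}.

For (c), take $r=2$ and $m=g$, and let $Z\subset H_g^{\ct}$ be a compact subvariety. By Proposition \ref{eta}(c), the closed set $\eta^{-1}(Z)\subset\Mbar_{0,n}$ lies in $U$ and maps onto $Z$. Proposition \ref{upper} gives $\dim Z\leq g-1$, and Theorem \ref{main} shows that this value is attained.
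\end{proof}

\begin{thebibliography}{99}

\bibitem{ACV} D. Abramovich, A. Corti and A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra 31 (2003).

\bibitem{ACampo} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).

\bibitem{Diaz} S. Diaz, \emph{Complete subvarieties of the moduli space of smooth curves}, in: Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46 (1987).

\bibitem{FvdG} C. Faber and G. van der Geer, \emph{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004).

\bibitem{Fed} M. Fedorchuk, \emph{Cyclic covering morphisms on $\Mbar_{0,n}$}, arXiv:1105.0655.

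\bibitem{GT} Q. Gendron and G. Tahar, \emph{Isoresidual fibration and resonance arrangements}, Lett. Math. Phys. 112 (2022).

\bibitem{GP} D. Glass and R. Pries, \emph{Hyperelliptic curves with prescribed $p$-torsion}, Manuscripta Math. 117 (2005).

\bibitem{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).

\bibitem{KS} S. Keel and L. Sadun, \emph{Oort's conjecture for $A_g\otimes\BC$}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Knudsen} F. Knudsen, \emph{The projectivity of the moduli space of stable curves, II: The stacks $M_{g,n}$}, Math. Scand. 52 (1983).

\bibitem{Mestre} J.-F. Mestre, \emph{Extensions r\'eguli\`eres de $\BQ(T)$ de groupe de Galois $\tilde A_n$}, J. Algebra 131 (1990).

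\bibitem{Zaal} C. Zaal, \emph{Complete subvarieties of moduli spaces of algebraic curves}, Ph.D. thesis, Universiteit van Amsterdam, 2005.

\end{thebibliography}

\end{document}
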